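# Rényi entropies of disjoint intervals in critical spin chains: a proof of the Calabrese–Cardy–Tonni formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the theta-function formulae that conformal field theory predicts for the integer Rényi entropies of any number of disjoint intervals in the critical Ising and XX chains. The proof covers a class of critical free-fermion spin chains, the moments of the partial transpose, and arbitrary replica permutations. It adapts the method by which Bayraktaroglu and Izyurov computed Ising correlations on a torus.

## 1. Introduction

### 1.1 The problem and earlier results

Let $\rho_A$ be the reduced density matrix of a set $A$ of sites in the ground state of a critical spin chain. If $A$ is a union of $N$ long intervals, conformal field theory predicts that $\operatorname{Tr}\rho_A^n$ is asymptotically a partition function on a Riemann surface of genus $(N-1)(n-1)$.

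Explicit predictions were given for $N=n=2$ in [FPS, ATC], for $N=2$ and all $n$ by Calabrese, Cardy and Tonni [CCT], and for all $N$ by Coser, Tagliacozzo and Tonni [CTT]. There are analogous predictions for partial transposes [CaTT] and other replica permutations [Ta]. They rest on field-theoretic arguments and numerics.

The closest rigorous or exact results are the following.

* One interval (genus zero) is treated by Toeplitz determinants [JK, KM, BEV].
* For two intervals, [FC, CTC] write $\operatorname{Tr}\rho_A^n$ exactly as a sum of Gaussian terms, and [CTC] matches these terms with spin structures numerically.
* Brightmore et al. [Br] analyse two intervals of a fermionic chain separated by one site. They describe macroscopic separation as out of reach.
* Longo and Xu [LX] compute the mutual information of free fermions directly in the continuum.
* For dimers, a different model, Basok [Bs] obtains ratios of theta constants on generic surfaces.

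We know of no earlier proof of the spin-chain prediction for any $N\ge2$. We prove it for all $N$ and all integers $n\ge2$.

### 1.2 Results

Let $a_j,b_j$ ($j\in\mathbb Z$) be the Jordan–Wigner Majorana operators, so that $\sigma^x_j\sigma^x_{j+1}=-ib_ja_{j+1}$. A state is *even* if it is invariant under conjugation by $\prod\sigma^z_j$.

We call an even state *critical free* if it obeys Wick's rule and its covariance projection $P$ on $\ell^2(\mathbb Z;\mathbb C^2)$ has the following form. It is a Fourier multiplier whose symbol $\hat P(\kappa)$ is a piecewise smooth rank-one orthogonal projection. The symbol has $\nu\ge1$ jumps $\kappa_\mu$, and
$$\hat P(\kappa_\mu+)=1-\hat P(\kappa_\mu-).$$
Put $c=\nu/2$ and $\Delta_n=\frac c6(n-\frac1n)$. The main examples are the ground states of
$$H=-\sum_j\Big(\tfrac{1+\gamma}2\sigma^x_j\sigma^x_{j+1}+\tfrac{1-\gamma}2\sigma^y_j\sigma^y_{j+1}+h\sigma^z_j\Big)$$
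with $|h|=1$, $\gamma\neq0$ (the Ising line, $c=\frac12$), or with $\gamma=0$, $|h|<1$ (the XX chain, $c=1$).

For one interval, $\operatorname{Tr}\rho_{[0,L)}^n\sim c_nL^{-\Delta_n}$ with $c_n>0$. This follows from [BEV], as recalled in Section 2.

Throughout, $x_1<\dots<x_m$ are integers depending on $L\to\infty$, and $x_\alpha/L\to u_\alpha$ with $u_1<\dots<u_m$. On a surface of genus $g$ with canonical cycles $\mathsf A_k,\mathsf B_k$, let $d\zeta_k$ be the normalised holomorphic differentials and $\tau$ the period matrix. Set
$$\theta[p,q](\zeta)=\sum_{k\in\mathbb Z^g}e^{\pi i(k+p)\cdot\tau(k+p)+2\pi i(k+p)\cdot(\zeta+q)}.$$
We write $\theta[e]=\theta[e](0)$. Sums over $e$ run over $\{0,\frac12\}^{2g}$.

**Theorem 1.** Consider a critical free state, an integer $n\ge2$, and $A=\bigcup_{k=1}^N[x_{2k-1},x_{2k})$. Put $\varepsilon_\alpha=(-1)^{\alpha-1}$. Let $\Sigma$ be the curve $y^n=\prod_\alpha(z-u_\alpha)^{\varepsilon_\alpha}$, of genus $g=(N-1)(n-1)$. Then
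$$\operatorname{Tr}\rho_A^n\sim c_n^N\prod_{\alpha<\alpha'}|x_\alpha-x_{\alpha'}|^{\varepsilon_\alpha\varepsilon_{\alpha'}\Delta_n}\cdot\frac1{2^g}\sum_e\left|\frac{\theta[e]}{\theta[e_*]}\right|^{2c}.\tag{1}$$
Here $e_*$ is the spin structure with divisor $(n-1)\sum_{\varepsilon_\alpha=1}\xi_\alpha-z^{-1}(\infty)$, where $\xi_\alpha$ is the point over $u_\alpha$. In the homology basis of [CTT], $e_*=0$.

Formula (1) also holds for the $n$-th moment of the partial transpose of $\rho_A$ over any subcollection of the intervals. In that case one reverses $\varepsilon_\alpha$ at both ends of each transposed interval, and defines $\Sigma$ and $e_*$ with the new signs.

For $c=\frac12$, (1) is the Ising formula of [CCT, CTT]. For $c=1$ and $N=2$, the matrix $\tau$ is imaginary and $2^{-g}\sum_e|\theta[e]|^2=\theta(0|2\tau)\theta(0|\tau/2)$. This gives the compact boson formula of [CCT] at the XX radius.

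The second theorem treats arbitrary permutations. Let $s_1,\dots,s_{m-1}\in S_n$ generate a transitive group. In $n$ independent copies of the chain, let $Z_L$ be the expectation of the operator that permutes the copies of the block $[x_\alpha,x_{\alpha+1})$ by $s_\alpha$, for every $\alpha$.

Build a branched cover $z:\Sigma\to\mathbb P^1$ from $n$ upper and $n$ lower half-planes. Glue upper half-plane $r$ to lower half-plane $s_\alpha(r)$ along $I_\alpha=[u_\alpha,u_{\alpha+1})$, and to lower half-plane $r$ outside $[u_1,u_m)$. Let $g$ be its genus and $\ell(\xi)$ the ramification index at $\xi$. Define
$$\mathcal N_L=\prod_{\xi:\,\ell(\xi)>1}\big(\operatorname{Tr}\rho_{[0,L)}^{\ell(\xi)}\big)^{1/2}.$$
Let $\Omega$ be the normalised fundamental bidifferential of $\Sigma$, and let $\Omega_{\rm reg}$ be the diagonal value of $\Omega-dz\,dz'/(z-z')^2$.

**Theorem 2.** There is a positive function $|\tau_B|(u)$, independent of the chain, such that for every critical free state
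$$\lim_{L\to\infty}\frac{Z_L}{\mathcal N_L}=|\tau_B|^{-c}\,\frac1{2^g}\sum_e|\theta[e]|^{2c}.\tag{2}$$
It is the modulus of the Bergman tau function [KK], in the sense that
$$\partial_{u_\alpha}\log|\tau_B|=-\operatorname{Re}\sum_{z(\xi)=u_\alpha}\operatorname{Res}_\xi\frac{\Omega_{\rm reg}}{dz}.\tag{3}$$

No genericity is assumed, so even theta constants may vanish. The multiplicative constant left free by (3) is fixed below by Fredholm determinants. We evaluate it in closed form only in the setting of Theorem 1. We do not treat non-integer $n$ or the von Neumann entropy.

### 1.3 Method

Bayraktaroglu and Izyurov [BI] proceed in four steps:

1. Split the quantity into sectors labelled by spin structures.
2. Read logarithmic derivatives from a fermionic observable, and integrate them using the Szegő kernel and the Hejhal–Fay identity.
3. Compare sectors by a continuous deformation around the cycles.
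4. Fix the last constant by merging points in pairs.

We apply this scheme to the replica surface. In step 3 they drag a spin around a cycle. We instead turn on a flux along the cycle, as Dubédat [Du] does for dimers.

As [BI] point out, their non-vanishing lemma fails in higher genus. We therefore normalise only by local factors, using a two-scale version of Basor's localisation [Ba, BEV], and we determine the signs of the sectors by a separate argument. The link between monomial Riemann–Hilbert problems, Szegő kernels and $\tau_B$ is due to Korotkin [Ko].

## 2. Spin structures on the lattice

A *monomial symbol* is a function $O:\mathbb R\to U(n)$ that equals $1$ outside $[u_1,u_m)$ and a constant $O_\alpha$ on $I_\alpha$, where $O_\alpha$ is the permutation matrix of $s_\alpha$ times a diagonal matrix. On the lattice, we let it equal $O_\alpha$ on $[x_\alpha,x_{\alpha+1})$.

Put $O_0=O_m=1$ and $M_\alpha=O_{\alpha-1}^{-1}O_\alpha$. The cycles of $M_\alpha$ correspond to the points of $\Sigma$ over $u_\alpha$. Call $O$ *admissible* if on every cycle of length $\ell$ the nonzero entries of $M_\alpha$ have product $(-1)^{\ell-1}$. The eigenvalues on that cycle are then $e^{2\pi i\beta}$, with
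$$\beta\in\mathcal B_\ell=\Big\{\frac{2k+1-\ell}{2\ell}:0\le k<\ell\Big\},\qquad\sum_{\mathcal B_\ell}\beta^2=\frac{\ell^2-1}{12\ell}.$$
Hence $M_\alpha=e^{X_\alpha}$ with $X_\alpha$ anti-Hermitian, traceless and of norm less than $\pi$.

If $O$ is real, so is $X_\alpha$. In that case the product $e^{X_1}\cdots e^{X_m}$, computed in $\mathrm{Spin}(n)$, equals $\pm1$. We call this sign $\operatorname{sgn}O$.

The gluing rule
$$f(x-i0)=O(x)f(x+i0)\tag{4}$$
defines a flat line bundle on $\Sigma\setminus z^{-1}\{u_\alpha\}$. This surface is homotopy equivalent to the graph $\mathcal G$ with vertices $1,\dots,n$ and edges $(\alpha,r)$ from $r$ to $s_\alpha(r)$. So monomial symbols, modulo constant diagonal conjugation, are exactly its flat unitary line bundles.

Let $\mathcal L_0$ be the spin bundle of characteristic $0$. Its two-valued section $\sqrt{dz}$ has monodromy $(-1)^{\ell(\xi)-1}$ around $\xi$. Thus $O$ is admissible exactly when the expressions $f\sqrt{dz}$ are sections of $\mathcal L_0\otimes\mathcal E$ with $\mathcal E$ flat on all of $\Sigma$.

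Write the multipliers of $\mathcal E$ along $\mathsf A_k,\mathsf B_k$ as $e^{2\pi ip_k},e^{-2\pi iq_k}$. Classes of admissible symbols then correspond bijectively to $(p,q)\in(\mathbb R/\mathbb Z)^{2g}$. Classes of real admissible symbols correspond to the $4^g$ half-integer characteristics. We set $\vartheta(O)=|\theta[p,q](0)|$. Note that $\vartheta(\bar O)=\vartheta(O)$.

Apply the Jordan–Wigner map to the $n$ copies of $[x_1,x_m)$, one copy after another. Write $\langle\cdot\rangle$ for the product state of the $n$ fermion species. For $O:\mathbb Z\to GL(n)$ equal to $1$ off a finite set, let $\Gamma(O)$ be its second quantisation, acting on the copy index. For skew-symmetric $X$,
$$\Gamma(e^X)=\exp\Big(\tfrac14\sum_{j,r,r'}X_{rr'}(j)\,(a_j^ra_j^{r'}+b_j^rb_j^{r'})\Big).\tag{5}$$
For a free state and $SO(n,\mathbb C)$-valued $O$, the standard Gaussian formula [BB] gives
$$\langle\Gamma(O)\rangle^2=D(O):=\det(1+(O-1)P).\tag{6}$$

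The following lemma extends the decomposition of [FC, CTC].

**Lemma 3.** For every even state,
$$Z_L=2^{-g}\sum_O\operatorname{sgn}(O)\,\langle\Gamma(O)\rangle,$$
where $O$ runs over the classes of real admissible symbols.

*Proof.* Let $\Pi_d$ project onto the vectors in which block $\alpha$ of copy $r$ has fermion parity $d_{\alpha,r}$. The spin permutation and the fermionic permutation $\Gamma(s)$ act identically on the occupation basis, up to the sign needed to reorder the blocks. So the spin permutation equals $\Gamma(s)\sum_d\chi(d)\Pi_d$ with $\chi(d)=\pm1$.

The state is even in each copy. Hence $\langle\Gamma(s)\Pi_d\rangle=0$ unless $d$ is a mod 2 cycle of $\mathcal G$. Expand $\chi$ in characters of the group of cycles. Each character is implemented by $\Gamma$ of a diagonal sign symbol. This and Parseval's identity give
$$Z_L=\sum_O\lambda_O\langle\Gamma(O)\rangle,\qquad\sum_O\lambda_O^2=1.$$
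Here $O$ runs over all classes of real monomial symbols, and the real numbers $\lambda_O$ do not depend on the state.

To find them, take the equal mixture of the two product states $\sigma^x\equiv1$ and $\sigma^x\equiv-1$. By transitivity, $Z_L=2^{1-n}$.

In fermionic terms, this state is a product over bonds, with $-ib_j^ra_{j+1}^r=1$. Each bond vector is annihilated by $b_j^rb_j^{r'}+a_{j+1}^ra_{j+1}^{r'}$ for $r\ne r'$, and it restricts to the normalised trace on the $a_{j+1}^r$.

Suppose $O$ takes values in $SO(n)$. Choose lifts $\tilde O_\alpha\in\mathrm{Spin}(n)$ with $\tilde O_0=\tilde O_m=1$. By (5), $\langle\Gamma(O)\rangle$ is the product of the normalised Clifford traces of $\tilde O_{\alpha-1}^{-1}\tilde O_\alpha$. The trace of a spin rotation is the product of the cosines of its half-angles.

A signed cycle contributes $2$ to $\det(1+M_\alpha)$ if it is admissible, and $0$ otherwise. So the expectation vanishes for inadmissible $O$. For admissible $O$ it equals
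$$\operatorname{sgn}(O)\prod_\alpha\det\Big(\frac{1+M_\alpha}2\Big)^{1/2}=\operatorname{sgn}(O)\,2^{-\sum_\xi(\ell(\xi)-1)/2}=\operatorname{sgn}(O)\,2^{1-g-n},$$
by the Riemann–Hurwitz formula.

If some $\det O_\alpha=-1$, the expectation also vanishes. Indeed, a coordinate reflection at site $j$ is implemented by $\pm ia_j^rb_j^r$, so the factor on a bond where $\det O$ changes is odd.

We conclude that $\sum_{\rm admissible}\lambda_O\operatorname{sgn}O=2^g$. This sum has $4^g$ terms, so equality holds in the Cauchy–Schwarz inequality. Thus $\lambda_O=2^{-g}\operatorname{sgn}O$ for admissible $O$, and all other $\lambda_O$ vanish. ∎

**One interval.** Let $C$ be a signed $n$-cycle with $C^n=(-1)^{n-1}$. For one interval, the only sector is $O=C$ on $[0,L)$. Thus $(\operatorname{Tr}\rho_{[0,L)}^n)^2$ is the product, over $\beta\in\mathcal B_n$, of the block Toeplitz determinants with symbols $1+(e^{2\pi i\beta}-1)\hat P$.

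Each symbol is piecewise smooth and has constant unimodular determinant. After multiplication by $e^{-\pi i\beta}$ it has real part $\cos\pi\beta>0$. Its jump exponents are $\pm\beta$ at each $\kappa_\mu$. By [BEV, §2], the modulus of such a determinant is asymptotic to a positive constant times $L^{-2\nu\beta^2}$. This gives $\operatorname{Tr}\rho^n_{[0,L)}\sim c_nL^{-\Delta_n}$.

## 3. The scaling limit of a sector

A *symbol* will now mean a right-continuous, piecewise smooth matrix function on $\mathbb R$ that is constant off a compact set and jumps only at the $u_\alpha$.

Fix a small $\delta>0$. Choose diffeomorphisms $\varrho_L\to\mathrm{id}$ in $C^\infty$, equal to the identity off a fixed compact set, with $\varrho_L(x)=x-x_\alpha/L+u_\alpha$ for $|x-u_\alpha|\le2\delta$. Put
$$f_L(j)=f(\varrho_L(j/L)),\qquad T_L(f)=Pf_LP,\qquad D_L(f)=D(f_L).$$
Let $P_\pm$ project $L^2(\mathbb R;\mathbb C^n)$ onto the Hardy spaces $H_\pm$ of the half-planes $\mathbb H_\pm$, and put $T_\pm(f)=P_\pm fP_\pm$. Inverses and determinants are taken on the range of the relevant projection. In particular $\det T_L(f)=D_L(f)$ when $f-1$ has compact support.

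To compare the lattice with the line, cut the momentum circle into arcs, each containing one $\kappa_\mu$ in its interior. Dilating each arc by $L$ about $\kappa_\mu$ gives an isometry
$$\iota_L:\ell^2(\mathbb Z;\mathbb C^2\otimes\mathbb C^n)\to\bigoplus_\mu L^2(\mathbb R;\mathbb C^2\otimes\mathbb C^n).$$
Convergence of lattice operators means convergence after conjugation by $\iota_L$.

If $\psi$ is piecewise continuous and $O(1/|x|)$, then $\iota_L$ sends the vectors $L^{-1/2}e^{i\kappa_\mu j}\psi(j/L)$ to a sequence converging to $\psi$ in the $\mu$-th summand. For $\psi\in C_c^\infty$ this is Poisson summation, and the general case follows by approximation.

It follows that $f_L\to f$ strongly, together with adjoints. Also, $P$ converges strongly to
$$\bigoplus_\mu\big(\hat P(\kappa_\mu+)\otimes P_++\hat P(\kappa_\mu-)\otimes P_-\big),$$
which is $\nu$ copies of $P_+\oplus P_-$. We will use that trace-norm convergence is preserved under multiplication by sequences that converge strongly together with their adjoints.

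Every $f\in C_c^\infty$ has a compactly supported extension $\tilde f$ to $\mathbb C$ with $\bar\partial\tilde f$ vanishing to infinite order on $\mathbb R$. The Cauchy–Pompeiu formula reads
$$f=\frac1\pi\int\bar\partial\tilde f(w)\,k_w\,d^2w,\qquad k_w(x)=\frac1{x-w}.\tag{7}$$
If $f$ is constant near $u_\alpha$, we take $\tilde f$ constant near $u_\alpha$.

**Lemma 4.** Suppose that one of the symbols $f,f'$ is smooth, or that $f-1$ and $f'-1$ have disjoint compact supports. Then $T_L(ff')-T_L(f)T_L(f')$ converges in trace norm to its continuum counterpart. The trace norms are uniformly bounded along smooth compact families of such pairs.

*Proof.* Put $J_\mu=\hat P(\kappa_\mu+)-\hat P(\kappa_\mu-)$. Integration by parts gives the kernel of $P$:
$$P(d)=\frac i{2\pi d}\sum_\mu J_\mu e^{i\kappa_\mu d}+O(d^{-2}).\tag{8}$$
For $f\in C_c^\infty$, write $[f_L,P]=Q_L+E_L$, where $Q_L$ has kernel
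$$\frac i{2\pi L}\sum_\mu J_\mu e^{i\kappa_\mu(j-j')}\,\frac{f(\varrho_Lx)-f(\varrho_Ly)}{x-y}\bigg|_{x=j/L,\ y=j'/L}.$$
By (7), the difference quotient is an integral of the rank-one kernels $k_w(x)k_w(y)$. Their sampled versions converge in trace norm and have trace norm $O(|\operatorname{Im}w|^{-2})$. By dominated convergence, $Q_L$ converges in trace norm to the continuum commutator.

The entries of $E_L$ are $O(L^{-1}(1+|j-j'|)^{-1})$, and they vanish unless $j$ or $j'$ is $O(L)$. So $E_L$ has Hilbert–Schmidt norm $O(L^{-1/2})$. For any symbol $f'$, (8) gives
$$\|[f'_L,P]\|_2^2\le\mathrm{const}\sum_{d\ge1}\frac{\min(d,L)}{d^2}=O(\log L).$$
Hence the products of $E_L$ with $[f'_L,P]$, in either order, tend to $0$ in trace norm. The smooth case now follows from
$$T(ff')-T(f)T(f')=-P[f,P][f',P]P.$$

For disjoint supports, the difference equals $-P(f-1)[\chi,P](f'-1)P$, where $\chi\in C_c^\infty$ equals $1$ on the first support and $0$ on the second. The term $Q_L$ of $[\chi_L,P]$ converges as before. The relevant block of $E_L$ has size $O(L)\times O(L)$ and entries $O(L^{-2})$. Its trace norm is therefore $O(L^{-1/2})$. ∎

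Fix a function $\varphi$ supported in $[-\delta,\delta]$ and smooth off $0$, with $|\varphi|\le\frac12$. We require $\varphi=-\frac12$ just to the left of $0$, and $\varphi=\frac12$ at $0$ and just to its right. Put
$$h_\alpha(x)=\exp(X_\alpha\varphi(x-u_\alpha)).$$
Since $\|X_\alpha\|<\pi$, the real part of $h_\alpha$ is bounded below by a positive constant. So $T_L(h_\alpha)$ and $T_\pm(h_\alpha)$ have uniformly bounded inverses.

**Proposition 5.** Let $O$ be obtained from $h_1\cdots h_m$ by multiplying on the left and right by finitely many factors $e^Y$ with $Y\in C_c^\infty$. Let $R_\pm$ be the same product with $h_\alpha$ replaced by $T_\pm(h_\alpha)$ and $e^Y$ replaced by $e^{T_\pm(Y)}$. Then the Fredholm determinants $F_\pm=\det(T_\pm(O)R_\pm^{-1})$ exist, and
$$\frac{D_L(O)}{\prod_\alpha D_L(h_\alpha)\prod_Y\exp\sum_j\operatorname{tr}Y_L(j)}\longrightarrow(F_+F_-)^\nu.\tag{9}$$
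The convergence is bounded along smooth compact families of complex $X_\alpha$ and $Y$ for which $\operatorname{Re}h_\alpha\ge\mathrm{const}>0$.

*Proof.* The left side is $\det(T_L(O)R_L^{-1})$, with $R_L$ defined like $R_\pm$. We have
$$T(e^Y)-e^{T(Y)}=\int_0^1\big(T(e^{tY}Y)-T(e^{tY})T(Y)\big)e^{(1-t)T(Y)}dt.$$
Use this identity and Lemma 4 to split off first the smooth factors and then the $h_\alpha$. This shows that $T_L(O)-R_L$ converges in trace norm.

The operators $R_L^{-1}$ are uniformly bounded, so they converge strongly together with their adjoints. The claim follows from continuity of the determinant in trace norm. ∎

In particular, $T_\pm(O)$ is Fredholm of index zero, and it is invertible exactly when $F_\pm\ne0$.

Now let $O$ be admissible. Then $G=O(h_1\cdots h_m)^{-1}$ is a smooth loop in $SU(n)$, equal to $1$ off a compact set. Subdividing a null-homotopy writes $G$ as a product of factors $e^Y$ with $Y$ anti-Hermitian. So (9) applies, and its exponential factors have modulus one.

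By diagonalisation and translation invariance,
$$\prod_\alpha D_L(h_\alpha)=\prod_\xi d_L(\ell(\xi)),\qquad d_L(\ell)=\prod_{\beta\in\mathcal B_\ell}D\big(e^{2\pi i\beta\varphi(\cdot/L)}\big)>0.$$
Positivity holds because the factors for $\pm\beta$ are nonzero complex conjugates.

The one-interval symbol has invertible $T_\pm$, since its eigenvalue functions have positive real part after multiplication by $e^{-\pi i\beta}$. So (9) shows that $\operatorname{Tr}\rho^\ell_{[0,L)}/d_L(\ell)$ tends to the $\nu$-th power of a positive constant depending only on $\ell$ and $\varphi$. Consequently
$$\frac{|D_L(O)|}{\mathcal N_L^2}\longrightarrow\Phi(O)^{2\nu},\qquad\Phi(O)^2=\mathrm{const}\cdot|F_+F_-|.\tag{10}$$
The constant is positive and depends only on $\varphi$ and the ramification indices. The formula for $\Phi$ does not involve the chain. Being a limit, $\Phi$ is also independent of $\varphi$ and of the factorisation with anti-Hermitian $Y$.

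Complex conjugation identifies $F_-$ for $O$ with $\overline{F_+}$ for $\bar O$. It therefore suffices to vary $F_+$.

## 4. The fermionic observable

An *observable* for an admissible $O$ is a matrix function $S(z,w)$, for $z,w\notin\mathbb R$, with two properties. It satisfies (4) in $z$, and $S^\circ(z,w)=S(z,w)-(z-w)^{-1}$ is of Hardy class in $z$ on both half-planes.

If $\vartheta(O)\neq0$, the bundle $\mathcal L_0\otimes\mathcal E$ has the Szegő kernel [Fay, Ch. II]
$$\frac{\theta[p,q](\zeta(\xi)-\zeta(\eta))}{\theta[p,q](0)\,\mathsf E(\xi,\eta)},$$
where $\mathsf E$ is the prime form. Divide it by $\sqrt{dz}\sqrt{dw}$ and let $\xi,\eta$ run over the sheets. The entries of the resulting matrix are $O(1/z)$ at infinity and $O(|z-u_\alpha|^{-(\ell-1)/2\ell})$ at a ramification point of index $\ell$. So this matrix is an observable.

Since $\mathsf E\sqrt{dz}\sqrt{dw}=(z-w)+O((z-w)^3)$, the expressions $S^\circ_{rr}(w,w)\,dw$ are the branches of the holomorphic differential
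$$\mathcal J=\sum_k\partial_k\log\theta[p,q](0)\,d\zeta_k.\tag{11}$$
We also define
$$\mathcal T(w)=\tfrac12(\partial_z-\partial_w)\operatorname{tr}S^\circ(z,w)\big|_{z=w}.$$
It is a sum over the fibre of $w$, so it extends holomorphically to $\mathbb C\setminus\{u_\alpha\}$.

**Lemma 6.** If $O$ has an observable, then $T=T_+(O)$ is invertible. Put
$$\mathcal D(V,W)=\operatorname{tr}(P_+VP_-OT^{-1})+\operatorname{tr}(T^{-1}P_+OP_-WP_+).$$
For matrix functions $V,W\in C_c^\infty$,
$$\mathcal D(V,W)=\frac1\pi\int_{\mathbb H_-}\operatorname{tr}\big(\bar\partial\tilde V\,S^\circ(w,w)\big)d^2w-\frac1\pi\int_{\mathbb H_+}\operatorname{tr}\big(\bar\partial\tilde W\,S^\circ(w,w)\big)d^2w.\tag{12}$$
For $\mathcal V=v\partial_x+v'/2$ with scalar $v\in C_c^\infty$, the commutator $[\mathcal V,P_+]$ is trace class and
$$\mathcal D(-\mathcal V,\mathcal V)=-\frac1\pi\int_{\mathbb C}\bar\partial\tilde v\;\mathcal T\,d^2w.\tag{13}$$

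*Proof.* For $w\in\mathbb H_-$, (4) gives $T\,S(\cdot+i0,w)=k_w$. The columns of the $k_w$ span a dense subspace of $H_+$, and $T$ is Fredholm of index zero. So $T$ is invertible. Projecting (4) also gives
$$P_-OT^{-1}k_w=S^\circ(\cdot-i0,w)\quad(w\in\mathbb H_-),$$
$$T^{-1}P_+Ok_w=-S^\circ(\cdot+i0,w)\quad(w\in\mathbb H_+).$$

For $w\in\mathbb H_\mp$, the operator $P_\pm k_wP_\mp$ is the map $f\mapsto f(w)k_w$. It vanishes for $w$ in the other half-plane. Likewise, $P_\pm(k_w\partial_x+k_w'/2)P_\mp$ is the map
$$f\mapsto\tfrac12f'(w)k_w-\tfrac12f(w)\,\partial_wk_w$$
for $w\in\mathbb H_\mp$, and it vanishes otherwise.

For bounded $w$, these operators have trace norm $O(|\operatorname{Im}w|^{-2})$. We may therefore insert (7) and take traces under the integral. This gives (12) and (13). ∎

### Comparing the sectors

**Proposition 7.** There is $\Psi(u)>0$ such that $\Phi(O)=\Psi(u)\vartheta(O)$ for every admissible $O$.

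*Proof.* Let $\Xi(x)=2\pi i\operatorname{diag}(\gamma_{\alpha,r})_r$ on $I_\alpha$, with $\gamma_{\alpha,r}$ real, and let $\Xi=0$ elsewhere. Regard $\gamma$ as a real 1-chain on $\Sigma$, giving weight $\gamma_{\alpha,r}$ to the copy of $I_\alpha$ that bounds upper half-plane $r$.

The symbols $O_t=Oe^{t\Xi}$ are all admissible exactly when $\Xi_\alpha-\Xi_{\alpha-1}$ sums to zero on every cycle of every $M_\alpha$. This says that $\gamma$ is a cycle.

Under this condition we can solve $M_\alpha^{-1}N_\alpha M_\alpha-N_\alpha=\Xi_\alpha-\Xi_{\alpha-1}$ with $N_\alpha$ diagonal and imaginary. Choose a diagonal imaginary $W\in C_c^\infty$ equal to $\Xi_{\alpha-1}-N_\alpha$ near each $u_\alpha$. Then $V=O(\Xi-W)O^{-1}$ is diagonal and constant near each $u_\alpha$, hence smooth, and
$$O_t=e^{tV}Oe^{tW}.$$

With this factorisation,
$$F_+(t)=\det\big(e^{-tT_+(V)}T_+(O_t)e^{-tT_+(W)}R_+^{-1}\big).$$
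The operator is $C^1$ in trace norm. Indeed, its derivative is obtained by replacing $T_+(O_t)$ with
$$P_+VP_-O_tP_++P_+O_tP_-WP_+.$$
In particular, $\Phi(O_t)$ is continuous in $t$.

Suppose $\vartheta(O)\ne0$. By (11), (12), Stokes' formula and the identity $O^{-1}VO+W=\Xi$,
$$\frac d{dt}\log F_+\Big|_{t=0}=\mathcal D(V,W)=-\int_\gamma\mathcal J.$$

The deformation multiplies the holonomy along a loop $\gamma'$ by $e^{2\pi it\,\gamma\cdot\gamma'}$. With $\mathsf A_k\cdot\mathsf B_k=1$, this means that $\gamma=-\sum_k(\dot q_k\mathsf A_k+\dot p_k\mathsf B_k)$ in homology. Differentiating the theta series gives
$$\partial_{q_k}\log\theta[p,q](0)=\int_{\mathsf A_k}\mathcal J,\qquad\partial_{p_k}\log\theta[p,q](0)=\int_{\mathsf B_k}\mathcal J+2\pi iq_k.$$
Hence $\frac d{dt}\log|F_+|=\frac d{dt}\log\vartheta(O_t)$. Applying this to $\bar O_t$ gives the same identity for $F_-$. So $\Phi/\vartheta$ is locally constant where $\vartheta\ne0$, and it is positive there by Lemma 6.

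The admissible symbols form a connected torus. The set $\{\vartheta=0\}$ is the preimage of the theta divisor, so it has real codimension two. Its complement is connected and dense, and $\Phi/\vartheta$ is constant on it. Continuity along the lines $O_t$ extends the identity to the zeros of $\vartheta$. ∎

### Moving the branch points

**Proposition 8.** If $O$ is real and admissible and $\vartheta(O)\ne0$, then
$$\partial_{u_\alpha}\log\Phi(O)=\operatorname{Re}\operatorname{Res}_{u_\alpha}\mathcal T.$$

*Proof.* Let $v\in C_c^\infty$ be real and constant on each $[u_\alpha-2\delta,u_\alpha+2\delta]$. Transport $O$ and its factorisation by the flow of $v$. For small times, each $h_\alpha$ is simply translated.

Conjugating by the unitary operators $e^{t\mathcal V}$, we may instead keep all symbols fixed and replace $P_+$ by $P_t=e^{t\mathcal V}P_+e^{-t\mathcal V}$. By Lemma 6, $P_t-P_+$ is $C^1$ in trace norm. Its derivative $\dot P=[\mathcal V,P_+]$ at $0$ is off-diagonal with respect to $H_+\oplus H_-$.

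Write each factor $T_+(f)$ as $1+P_tkP_t$, where $k=f-1$. The logarithmic derivative of $F_+$ is a signed sum of contributions from its factors. The unitary factors $e^{P_tYP_t}$ contribute imaginary numbers. The factor $T_+(f)$ contributes
$$\operatorname{tr}\big(\dot P\,k\,T_+(f)^{-1}P_+\big)+\operatorname{tr}\big(T_+(f)^{-1}P_+k\dot P\big)=\operatorname{tr}(K\dot P),$$
where
$$K=(1+kP_+)^{-1}k=k(1+P_+k)^{-1}.$$

For $f=O$, the left side is $\mathcal D(-\mathcal V,\mathcal V)$. For $f=h_\alpha$, we have $K=\chi K\chi$, where $\chi$ is the indicator of $[u_\alpha-\delta,u_\alpha+\delta]$. The flow is a translation there, so $\chi\dot P\chi=0$ and the contribution vanishes.

Finally, (13) and Stokes' formula give $\mathcal D(-\mathcal V,\mathcal V)=\sum_\alpha v(u_\alpha)\operatorname{Res}_{u_\alpha}\mathcal T$. Since $\bar O=O$, $\log|F_-|$ has the same derivative as $\log|F_+|$. ∎

## 5. The signs

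Formula (6) determines each sector only up to sign. We now show that there is no cancellation in Lemma 3.

**Proposition 9.** For every real admissible $O$,
$$\operatorname{sgn}(O)\,\langle\Gamma(O)\rangle/\mathcal N_L\longrightarrow\Phi(O)^\nu.$$

*Proof.* The absolute value converges by (6) and (10). Adding a trivial coordinate changes neither $\langle\Gamma(O)\rangle$, $\operatorname{sgn}O$ nor $\ker T_+(O)$, so we may work in $SO(n)$ with $n\ge3$.

The lift of the smooth loop $G=O(h_1\cdots h_m)^{-1}$ to $\mathrm{Spin}(n)$ runs from $1$ to $\operatorname{sgn}O$. Hence
$$O=G_*\,e^{Y_1}\cdots e^{Y_l}\,h_1\cdots h_m$$
with real skew-symmetric $Y_k\in C_c^\infty$. Here $G_*=1$ if $\operatorname{sgn}O=1$. Otherwise $G_*$ is a smooth loop of rotations in one plane, winding once.

Define $O_t$ by multiplying every $Y_k$ and $X_\alpha$ by $t\in\mathbb C$. It takes values in $SO(n,\mathbb C)$. A nontrivial $G_*$ diagonalises into scalar symbols of winding numbers $1,-1,0,\dots,0$. In that case $T_+(G_*)$ has index zero and a one-dimensional kernel. In both cases, Lemma 4 and Proposition 5 show that $T_+(O_t)$ is Fredholm of index zero for $t\in[0,1]$.

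*A local normal form.* Fix $t_0\in[0,1]$. The spaces $H_\pm$ and $O_tH_+$ are isotropic for the symmetric bilinear form $(f,f')=\int f^{\mathsf T}f'$. Put $\mathcal K=O_{t_0}H_+\cap H_-$, which is isomorphic to $\ker T_+(O_{t_0})$.

By isotropy, $\bar{\mathcal K}\subset H_+$ is orthogonal to the range of $T_+(O_{t_0})$. Since the index is zero, that range is exactly $H_+\ominus\bar{\mathcal K}$. Consider the isotropic, mutually orthogonal spaces
$$\Lambda_+=\mathcal K\oplus(H_+\ominus\bar{\mathcal K}),\qquad\Lambda_-=\bar{\mathcal K}\oplus(H_-\ominus\mathcal K).$$
The space $O_{t_0}H_+$ projects bijectively onto $\Lambda_+$. So for complex $t$ near $t_0$, $O_tH_+$ is the graph of a holomorphic family $\mathfrak B_t:\Lambda_+\to\Lambda_-$.

Let $\mathfrak b_t:\mathcal K\to\bar{\mathcal K}$ be the corresponding block of $\mathfrak B_t$. Isotropy of the graph says that $\mathfrak b_t$ is a skew-symmetric matrix in dual bases. In the coordinates given by $\Lambda_+$, the projection $O_tH_+\to H_+$ is block triangular with diagonal blocks $\mathfrak b_t$ and $1$. Thus $T_+(O_t)$ equals $\mathfrak b_t\oplus1$ times an invertible holomorphic family.

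A skew-symmetric matrix has even rank, and its determinant is the square of its Pfaffian. We obtain two conclusions.

(a) The parity of $\dim\ker T_+(O_t)$ is constant on $[0,1]$.

(b) If $G_*=1$, every zero of $F_+(t)$ on $[0,1]$ has even order. Here $F_+\not\equiv0$ because $F_+(0)=1$.

*The case $\operatorname{sgn}O=-1$.* By (a), $\ker T_+(O)$ has odd dimension. So $\Phi(O)=0$ and the claim holds.

*The case $\operatorname{sgn}O=1$.* On a small complex neighbourhood of $[0,1]$, consider the holomorphic functions
$$r_L(t)=\frac{\langle\Gamma(O_t)\rangle}{\prod_\alpha\langle\Gamma(h_\alpha^t)\rangle}.$$
For $t\in[0,1]$ the denominator is positive. Indeed, by (6) its square is a product of nonzero conjugate pairs, and it equals $1$ at $t=0$.

By (6) and (9), $r_L(t)^2$ converges boundedly to $\big(F_+(t)\overline{F_+(\bar t)}\big)^\nu$. By Montel's theorem, the $r_L$ form a normal family. Any subsequential limit $r$ is holomorphic, satisfies $r(0)=1$, and has $r^2=|F_+|^{2\nu}$ on $[0,1]$.

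So $r$ is real on $[0,1]$, and by (b) its zeros there have even order. It cannot change sign, and therefore $r_L(1)\to|F_+(1)|^\nu\ge0$. This proves the claim. ∎

## 6. Proofs of the theorems

**Proof of Theorem 2.** Lemma 3 and Propositions 7 and 9 give (2), with $|\tau_B|=\Psi^{-2}$.

To prove (3), choose a real admissible $O$ whose characteristic $e$ has $\theta[e]\ne0$. This is possible because the theta constants never vanish simultaneously. The characteristic $e$ is then even.

The Hejhal–Fay identity [Fay, Ch. II] says that the square of the Szegő kernel equals
$$\Omega(\xi,\eta)+\sum_{k,l}\frac{\partial_k\partial_l\theta[e]}{\theta[e]}\,d\zeta_k(\xi)\,d\zeta_l(\eta).$$
Expanding at the diagonal and using Proposition 8, we get
$$\partial_{u_\alpha}\log\Phi(O)=\frac12\operatorname{Re}\sum_{z(\xi)=u_\alpha}\operatorname{Res}_\xi\frac1{dz}\Big(\Omega_{\rm reg}+\sum_{k,l}\frac{\partial_k\partial_l\theta[e]}{\theta[e]}\,d\zeta_k\,d\zeta_l\Big).$$
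The Rauch formula [Ko, §3.2] and the heat equation state that
$$\partial_{u_\alpha}\tau_{kl}=2\pi i\sum_{z(\xi)=u_\alpha}\operatorname{Res}_\xi\frac{d\zeta_k\,d\zeta_l}{dz},\qquad d\theta[e]=\frac1{4\pi i}\sum_{k,l}\partial_k\partial_l\theta[e]\,d\tau_{kl}.$$
So the sum over $k,l$ contributes exactly $\partial_{u_\alpha}\log|\theta[e]|$. The remaining term is $\partial_{u_\alpha}\log\Psi$, which proves (3). ∎

**Proof of Theorem 1.** The moment in question equals $Z_L$ for the following permutations: an $n$-cycle on each untransposed interval, its inverse on each transposed interval, and the identity on the gaps. The corresponding cover is the curve $\Sigma$ of the theorem.

*An explicit sector.* Consider the real admissible symbol
$$O_*(x)=C^{\sum_{u_\alpha\le x}\varepsilon_\alpha}.$$
Following [CFH], diagonalise $C$. An observable is then
$$S(z,w)=\frac1{z-w}\operatorname{diag}\Big(\prod_\alpha\frac{(z-u_\alpha)^{\beta\varepsilon_\alpha}}{(w-u_\alpha)^{\beta\varepsilon_\alpha}}\Big)_{\beta\in\mathcal B_n},$$
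with principal branches. The Hardy condition holds because $|\beta|<\frac12$ and $\sum\varepsilon_\alpha=0$. By Lemma 6, $\Phi(O_*)>0$. Hence $\vartheta(O_*)>0$ by Proposition 7.

Expanding at the diagonal gives
$$\mathcal T(w)=\frac{n^2-1}{24n}\Big(\sum_\alpha\frac{\varepsilon_\alpha}{w-u_\alpha}\Big)^2.$$
Proposition 8 now yields
$$\Phi(O_*)^\nu=\mathrm{const}\cdot\prod_{\alpha<\alpha'}|u_\alpha-u_{\alpha'}|^{\varepsilon_\alpha\varepsilon_{\alpha'}\Delta_n}.\tag{14}$$

*The constant equals one.* Take all intervals of length $1$, with exactly $L$ lattice sites each. Write $O_*=\prod_kO^{(k)}$, with one factor for each interval. The operators $T_L(O^{(k)})$ are uniformly invertible, and $\prod_k|D_L(O^{(k)})|=\mathcal N_L^2$. By Lemma 4,
$$\Phi(O_*)^2=\prod_\pm\Big|\det\Big(T_\pm(O_*)\Big(\prod_kT_\pm(O^{(k)})\Big)^{-1}\Big)\Big|.$$

Now send the mutual distances to infinity. Up to scale, this merges the endpoints in pairs. The kernel $1/(x-y)$ between two unit intervals at distance $d$ has trace norm $O(1/d)$, by its power series. So both determinants tend to $1$.

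The product in (14) also tends to $1$, because the two ends of each interval carry opposite signs. Hence the constant in (14) equals $1$.

Insert $\Psi=\Phi(O_*)/\vartheta(O_*)$ in (2). Since $\mathcal N_L\sim c_n^NL^{-N\Delta_n}$ and $\sum_{\alpha<\alpha'}\varepsilon_\alpha\varepsilon_{\alpha'}=-N$, we obtain (1), with $e_*$ the characteristic of $O_*$.

*Identification of $e_*$.* Take $\beta=(n-1)/2n$. Multiply the corresponding eigenvector of $C$ by $\prod_\alpha(z-u_\alpha)^{\beta\varepsilon_\alpha}\sqrt{dz}$. This gives a meromorphic section of the spin bundle of $O_*$. It has order $(n-1)(1+\varepsilon_\alpha)/2$ at $\xi_\alpha$, simple poles over $\infty$, and no other zeros or poles. This is the stated divisor.

In the untransposed case, the $\mathsf A$-cycles of [CTT] are sums of lifts of loops around the intervals. The $\mathsf B$-cycles are sums of lifts of loops around the gaps. Within each family the lifts are disjoint.

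Along each such lift $O_*$ has trivial holonomy, and the lift projects to an embedded planar loop. So the spin structure is the bounding one along it, and its quadratic form [Jo] vanishes on all $\mathsf A_k$ and $\mathsf B_k$. By the standard correspondence between quadratic forms and theta characteristics [At, Jo], this means $e_*=0$. ∎

## References

[At] M. Atiyah, *Riemann surfaces and spin structures*, Ann. Sci. École Norm. Sup. 4 (1971).

[ATC] V. Alba, L. Tagliacozzo, P. Calabrese, *Entanglement entropy of two disjoint blocks in critical Ising models*, arXiv:0910.0706.

[Ba] E. Basor, *A localization theorem for Toeplitz determinants*, Indiana Univ. Math. J. 28 (1979).

[BB] R. Balian, E. Brézin, *Nonunitary Bogoliubov transformations and extension of Wick's theorem*, Nuovo Cimento B 64 (1969).

[BEV] E. Basor, T. Ehrhardt, J. Virtanen, *Asymptotics of block Toeplitz determinants with piecewise continuous symbols*, arXiv:2307.00825.

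[BI] B. Bayraktaroglu, K. Izyurov, *Critical Ising correlations on a torus*, arXiv preprint, June 2025.

[Br] L. Brightmore, G. Gehér, A. Its, V. Korepin, F. Mezzadri, M. Mo, J. Virtanen, *Entanglement entropy of two disjoint intervals separated by one spin in a chain of free fermion*, arXiv:1912.08658.

[Bs] M. Basok, *Dimers on Riemann surfaces and compactified free field*, arXiv:2309.14522.

[CaTT] P. Calabrese, L. Tagliacozzo, E. Tonni, *Entanglement negativity in the critical Ising chain*, J. Stat. Mech. (2013) P05002.

[CCT] P. Calabrese, J. Cardy, E. Tonni, *Entanglement entropy of two disjoint intervals in conformal field theory*, I and II, J. Stat. Mech. (2009) P11001 and (2011) P01021.

[CFH] H. Casini, C. Fosco, M. Huerta, *Entanglement and alpha entropies for a massive Dirac field in two dimensions*, J. Stat. Mech. (2005) P07007.

[CTC] A. Coser, E. Tonni, P. Calabrese, *Spin structures and entanglement of two disjoint intervals in conformal field theories*, J. Stat. Mech. (2016) 053109.

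[CTT] A. Coser, L. Tagliacozzo, E. Tonni, *On Rényi entropies of disjoint intervals in conformal field theory*, J. Stat. Mech. (2014) P01008.

[Du] J. Dubédat, *Dimers and families of Cauchy–Riemann operators I*, J. Amer. Math. Soc. 28 (2015).

[Fay] J. Fay, *Theta functions on Riemann surfaces*, Lecture Notes in Math. 352, Springer, 1973.

[FC] M. Fagotti, P. Calabrese, *Entanglement entropy of two disjoint blocks in XY chains*, J. Stat. Mech. (2010) P04016.

[FPS] S. Furukawa, V. Pasquier, J. Shiraishi, *Mutual information and boson radius in a c=1 critical system in one dimension*, Phys. Rev. Lett. 102 (2009) 170602.

[JK] B.-Q. Jin, V. Korepin, *Quantum spin chain, Toeplitz determinants and the Fisher–Hartwig conjecture*, J. Stat. Phys. 116 (2004).

[Jo] D. Johnson, *Spin structures and quadratic forms on surfaces*, J. London Math. Soc. 22 (1980).

[KK] A. Kokotov, D. Korotkin, *Tau-function on Hurwitz spaces*, arXiv:math-ph/0202034.

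[KM] J. Keating, F. Mezzadri, *Random matrix theory and entanglement in quantum spin chains*, Comm. Math. Phys. 252 (2004).

[Ko] D. Korotkin, *Solution of matrix Riemann–Hilbert problems with quasi-permutation monodromy matrices*, Math. Ann. 329 (2004), arXiv:math-ph/0306061.

[LX] R. Longo, F. Xu, *Relative entropy in CFT*, arXiv:1712.07283.

[Ta] K. Tasuki, *Rényi multi-entropy from Riemann surfaces*, arXiv:2611.34715.
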